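\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=150mm,textheight=240mm,centering]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\DC}{\mathcal D}
\newcommand{\SC}{\mathcal S}
\newcommand{\eps}{\varepsilon}

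\title{Topology of geodesically complete CAT spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 57N60, 57Q15, 52A20}
\keywords{CAT spaces, cell-like maps, triangulation, stability, DC functions}

\begin{document}
\begin{abstract}
We prove that every locally compact, geodesically complete space with curvature bounded above admits cell-like maps with arbitrarily small fibers onto polyhedra of the same dimension. For compact spaces, the same polyhedron serves for all nearby spaces with the same bounds. Thus triangulability and topological stability, which both fail under upper curvature bounds, hold in all dimensions up to cell-like maps.
\end{abstract}
\maketitle

\section{Introduction}

Lytchak \cite{Lytchak} has recently confirmed Kleiner's conjecture that the covering dimension of a space with curvature bounded above equals its geometric dimension. Thus a space of geometric dimension $n$ admits maps with arbitrarily small fibers to $n$-dimensional polyhedra. Such maps record the dimension, but they may destroy the rest of the topology. This paper addresses the question of how far the space itself is from being a polyhedron.

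The established setting for this question is the class of \emph{GCBA spaces}: separable, locally compact, locally geodesically complete spaces with curvature bounded above. Their structure theory was developed by Lytchak and Nagano \cite{LN,LNtop}, in close analogy with the theory of Alexandrov spaces. The analogy stops at Perelman's theorems on conical neighborhoods and stability, see \cite{Kapovitch}. Kleiner \cite{Kleiner} observed that a two-dimensional GCBA space need not be triangulable, and topological stability fails already for finite graphs; see \cite[Section~1.2]{LNtop}.

Our main result says that the failure of triangulability is always confined to arbitrarily small contractible sets:

\begin{maintheorem}\label{thm:main}
Let $X$ be a GCBA space and let $\mathcal U$ be an open cover of $X$. There exist a locally finite polyhedron $K$ with $\dim K=\dim X$ and a proper continuous surjection
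\[
 \Phi:X\longrightarrow K
\]
such that every fiber of $\Phi$ is an absolute retract contained in a member of $\mathcal U$.
\end{maintheorem}

In particular, $\Phi$ is cell-like. Hence $\Phi^{-1}(V)\to V$ is a proper homotopy equivalence for every open $V\subset K$, see \cite{Lacher}. The same relaxation of the notion of homeomorphism yields an analogue of Perelman's stability theorem:

\begin{maintheorem}\label{thm:stability}
Fix $\kappa\in\R$ and $r_0>0$. Let $X_i$ be compact GCBA spaces whose closed balls of radius $r_0$ are $\CAT(\kappa)$, and assume that $X_i$ converge to a compact space $X$ in the Gromov--Hausdorff topology. For every $\eps>0$ there is one finite polyhedron $K$ such that $X$ and all but finitely many $X_i$ admit continuous surjections onto $K$ whose fibers are absolute retracts of diameter less than $\eps$.
\end{maintheorem}

Together with the compactness theorem \cite[Theorem~1.5]{LN}, this gives a finiteness statement. Here volume refers to the canonical measure of \cite{LN}.

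\begin{maincorollary}
Fix $\kappa$ and $r_0,\eps>0$, as well as upper bounds for dimension, diameter and volume. There are finitely many finite polyhedra such that every compact geodesic GCBA space with these bounds, whose closed $r_0$-balls are $\CAT(\kappa)$, admits a cell-like map with fibers of diameter less than $\eps$ onto one of them.
\end{maincorollary}

The closest earlier results are the following. In dimension two, Nagano, Shioya and Yamaguchi \cite{NSY1,NSY2} described the local structure of GCBA spaces and constructed Lipschitz homotopy approximations by polyhedra. The local topology of homology manifolds, and stability for limits of Riemannian manifolds, were settled in \cite{LNtop}. For general GCBA spaces, strainer maps and noncritical distance maps are known to be local fibrations \cite{LNtop,Fujioka}, and nearby spaces are homotopy equivalent with small control \cite{Petersen}.

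Theorem~\ref{thm:main} is not a consequence of local contractibility. The exotic homology manifolds of \cite{BFMW} have no cell-like maps onto polyhedra, since such maps preserve Quinn's index \cite{Quinn}. Local compactness cannot be omitted either. In a geodesically complete real tree that branches at every point, each compact connected set has at least three complementary components, so there is no cell-like map onto a graph. We do not know whether geodesic completeness can be omitted.

The proof cuts $X$ into contractible cells by level sets of differences of convex functions. The polyhedron $K$ is dual to this decomposition. The main tool is a Sard theorem that does not refer to any stratification of $X$. Geodesic completeness implies that, locally, every point minimizes some member of a fixed finite-dimensional family of convex functions, as in Kleiner's barycentric simplices \cite{Kleiner}. Critical points then give rise to segments on the boundary of a convex set, and we count these by the method of Ewald, Larman and Rogers \cite{ELR}. For differences of convex functions on Euclidean space, this connection was used in \cite{PR,FPR}.

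Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:regular} introduces regular maps and shows that the homotopy types of their level sets are stable. Section~\ref{sec:sard} proves the Sard theorem. Section~\ref{sec:reduction} reduces Theorems~\ref{thm:main} and~\ref{thm:stability} to the statement that a regular level set can be cut into contractible pieces.

This statement is proved in Section~\ref{sec:induction} by induction on the codimension. A generic function has finitely many critical points, but this alone gives no control of its level sets near them. We therefore modify the function so that it is regular, with a uniform constant, outside a finite set. The uniform constant produces contractible neighborhoods of the exceptional points that are compatible with the level sets.

\section{Preliminaries}\label{sec:prelim}

\subsection{GCBA spaces}
We refer to \cite{AKP,BH,LN} for background. Throughout, $X$ is a GCBA space, $d_p$ is the distance function from $p$, and $B_r(p)$ is the \emph{closed} ball. A function is \emph{$\lambda$-convex} if its second derivative along every unit speed geodesic is at least $\lambda$ in the sense of distributions. It is \emph{semiconvex} if this holds for some $\lambda\in\R$.

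We call $B_r(p)$ \emph{tiny} if $B_{10r}(p)$ is a compact $\CAT(\kappa)$ space for some $\kappa\ge0$ with $100r\sqrt\kappa\le1$. Then geodesics in $B_{10r}(p)$ are unique and depend continuously on their endpoints. For $q\in B_{10r}(p)$, the function $d_q$ is convex and $d_q^2$ is $\frac32$-convex on this ball. Geodesics starting in $B_r(p)$ extend to length $9r$.

The space $X$ is an absolute neighborhood retract \cite{Kramer}. Its dimension is locally finite. The covering dimension of $X$ equals its Hausdorff dimension, and it is the supremum of the dimensions of Euclidean balls embedded in $X$ \cite[Theorem~1.1]{LN}.

\subsection{DC functions}\label{subsec:dc}
Consider the functions $\theta\circ d_p$, where $B_r(p)$ is tiny and $\theta:[0,\infty)\to\R$ is smooth, nondecreasing, and constant on $[5r,\infty)$. Let $\SC$ be the smallest class containing these functions and the constants that is closed under sums, positive multiples, maxima, and $\varphi\mapsto\max(\varphi,0)^2$. Its members are Lipschitz, semiconvex, and constant outside a compact set.

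Put $\DC=\SC-\SC$. This is an algebra, closed under maxima and minima. It contains cut-off functions for all compact sets, as well as the distance function from a finite set, truncated at a small value. Perturbations in $\DC$ are measured in the norm $\sup|f|+\Lip f$. All maps to $\R^k$ denoted by $F$ or $H$ have coordinates in $\DC$. The case $k=0$ is allowed.

\section{Regular maps}\label{sec:regular}

\subsection{Moves}
A \emph{move} at a point $x$ of a metric space $Y$ is a continuous map $T:O\times[0,\tau]\to Y$, where $O$ is a neighborhood of $x$ and $\tau>0$, such that $d(T(y,t),y)\le t$. It \emph{raises} a function $f$ \emph{at rate} $\mu>0$ if
\[
 f(T(y,t))\ge f(y)+\mu t\qquad\text{for all }y,t.
\]
It \emph{lowers} $f$ if it raises $-f$. It is \emph{tangent} to a map $F$ if $F(T(y,t))=F(y)$ for all $y,t$. These are the deformations that define the weak slope in \cite{DM}. The next lemma is a continuous version of Caristi's iteration.

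\begin{lemma}\label{lem:retraction}
Let $\Omega$ be an open subset of a separable, locally compact metric space $Y$, and let $V:Y\to[0,\infty)$ be continuous. Assume that at each point of $\Omega\cap\{V>0\}$ some move lowers $V$ at rate $\mu$. Let $\Omega'$ be the set of points $y$ for which $B_{V(y)/\mu}(y)$ is a compact subset of $\Omega$. Then there is a continuous map
\[
 \pi:\Omega'\longrightarrow\{V=0\}\qquad\text{with}\qquad d(y,\pi(y))\le V(y)/\mu.
\]
If all these moves preserve a given continuous map, then so does $\pi$.
\end{lemma}

\begin{proof}
Choose countably many of the moves $T_j$, and continuous functions $0\le\tau_j\le2^{-j}$ with compact supports, such that the sets $\{\tau_j>0\}$ cover $\Omega\cap\{V>0\}$ and $y\mapsto T_j(y,\tau_j(y))$ extends continuously by the identity. Each resulting map $P_j$ satisfies
\[
 \mu\,d(y,P_jy)\le V(y)-V(P_jy),
\]
and hence preserves $\Omega'$. The compositions $P_j\circ\dots\circ P_1$ converge uniformly on $\Omega'$ to a continuous map $P$ satisfying the same inequality. If $V(y)>0$, the first $j$ with $\tau_j(y)>0$ decreases $V$. Thus the fixed points of $P$ are the zeros of $V$.

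By the inequality, the iterates $P^ly$ converge to a point $\pi(y)\in\Omega'$. This point is fixed by $P$, so $V(P^ly)\to0$. Since $d(P^ly,\pi(y))\le V(P^ly)/\mu$ and $V\circ P^l$ is continuous, $\pi$ is continuous.
\end{proof}

\subsection{Regularity}
\begin{definition}
A map $F:X\to\R^k$ is \emph{regular} at $x$ if for every unit vector $\xi\in\R^k$ some move at $x$ raises $\xi\cdot F$. It is \emph{$\mu$-regular} if all rates can be taken equal to $\mu$. It is \emph{uniformly regular} on a set if one $\mu$ works at all points of this set.
\end{definition}

By compactness of the unit sphere, finitely many moves suffice at each point, at the cost of an arbitrarily small loss in the rate. Hence regularity is an open condition. On compact sets it is uniform and stable under small perturbations of $F$.

\begin{lemma}\label{lem:lifting}
Let $F$ be $\mu$-regular at $x$. On a neighborhood of $(x,0)$ in $X\times\R^k$ there is a continuous map $S$ to $X$ with
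\[
 F(S(y,w))=F(y)+w,\qquad d(S(y,w),y)\le2|w|/\mu.
\]
\end{lemma}

\begin{proof}
Let $F$ be $\frac34\mu$-regular on an open neighborhood $O$ of $x$, and put $V(y,z)=|z-F(y)|$. At a point of $O\times\R^k$ with $V>0$, use in the first factor a move raising $\xi\cdot F$, where $\xi=(z-F(y))/V$. After shrinking its domain, it lowers $V$ at rate $\mu/2$. Lemma~\ref{lem:retraction} gives a map $\pi$ preserving $z$. Let $S(y,w)$ be the first coordinate of $\pi(y,F(y)+w)$.
\end{proof}

We record three consequences for a map $F$ that is $\mu$-regular at $x$.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} For each $w\ne0$, the map $S(y,tw)$ becomes a move after rescaling time. Along it, $F$ changes exactly in the direction $w$. Moreover, $F$ is open at $x$. Since $F$ is Lipschitz, every neighborhood of $x$ has dimension at least $k$.
\item\label{R2} If a move satisfies $|F(T(y,t))-F(y)|\le\theta t$, then the \emph{corrected} map
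\[
 S\bigl(T(y,t),\,F(y)-F(T(y,t))\bigr)
\]
preserves $F$ and is within distance $2\theta t/\mu$ of $T(y,t)$. After slowing it down by the factor $1+2\theta/\mu$, it is a move tangent to $F$.
\item\label{R3} For $f\in\DC$, the map $(F,f)$ is regular at $x$ if and only if $f$ can be raised and lowered by moves tangent to $F$. The rates of these moves and the regularity constant bound each other in terms of $\mu$ and $\Lip f$.
\end{enumerate}

The ``only if'' part of \ref{R3} is \ref{R1} for $(F,f)$. For the converse, consider $\xi\cdot F+\alpha f$. If $|\alpha|\Lip f\le\mu|\xi|/2$, use a move raising $\xi\cdot F$. Otherwise use a tangent move.

If $F$ is regular at $x$ and $(F,f)$ is not, we call $x$ a \emph{critical point} of $f$ relative to $F$.

\subsection{Pieces}
A \emph{piece} is a set $P=H^{-1}(Q)$, together with its description by a map $H:X\to\R^N$ and a product $Q$ of closed intervals. The intervals may be unbounded or consist of one point. If $X$ is noncompact, we require that the value of $H$ at infinity does not lie in $Q$. Thus pieces are compact.

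A vector $\xi\in\R^N$ is \emph{inward} at $x\in P$ if $\xi\cdot(z-H(x))\ge0$ for all $z\in Q$. The piece is \emph{admissible} if, for every $x\in P$ and every nonzero inward $\xi$, some move at $x$ raises $\xi\cdot H$. For example, this holds if at each point the equations and the active inequalities form a regular map.

\begin{lemma}\label{lem:pieces}
Let $P=H^{-1}(Q)$ be admissible. Then $P$ is a neighborhood retract of $X$. If $H$ and the finite endpoints of $Q$ are changed sufficiently little, the new piece $P'$ is admissible and homotopy equivalent to $P$. If one of $P,P'$ contains the other, the inclusion is a homotopy equivalence.
\end{lemma}

Here an interval consisting of one point may be replaced by a short interval.

\begin{proof}
Let $P'=H'^{-1}(Q')$ and $V'=\operatorname{dist}(H',Q')$. For small changes, $P'$ lies in any prescribed neighborhood of $P$. This settles the case $P=\varnothing$.

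Let $y$ be close to $x\in P$. If $y\in P'$, all inward vectors at $y$ are inward at $x$. If $y\notin P'$, the vector from $H'(y)$ to its nearest point in $Q'$ is inward at $x$. By compactness, there are a neighborhood $\Omega$ of $P$ and $\mu>0$ such that, for all small changes, $P'$ is admissible and $V'$ can be lowered at rate $\mu$ on $\Omega\setminus P'$. Lemma~\ref{lem:retraction} provides, on a fixed neighborhood $O$ of $P$, retractions
\[
 \pi':O\longrightarrow P',\qquad d(y,\pi'(y))\le V'(y)/\mu.
\]
Let $\pi$ be the retraction onto $P$.

As the change tends to zero, the displacements of $\pi'|_P$ and $\pi|_{P'}$ tend to zero uniformly. Their compositions are therefore joined to the identities by geodesic homotopies inside $O$. Composing these homotopies with $\pi$ and $\pi'$ shows that the two maps are homotopy inverse. If the pieces are nested, one of the maps is the inclusion.
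\end{proof}

In particular, the homotopy type is constant along a continuous family of admissible pieces.

\subsection{Radial moves}
For strainer maps, the following statement corresponds to \cite[Proposition~9.4]{LN}.

\begin{lemma}\label{lem:radial}
Given $H:X\to\R^k$, $x\in X$ and $\mu>0$, there are $r,\theta>0$ with the following property. If $H$ is $\mu$-regular at $y$ and
\[
 0<d(x,y)\le r,\qquad |H(y)-H(x)|\le\theta\,d(x,y),
\]
then $d_x$ can be raised and lowered at rate $1/4$ by moves at $y$ tangent to $H$.
\end{lemma}

\begin{proof}
Consider the compact space of geodesics $\gamma$ of a fixed small length starting at $x$. Near $x$, the coordinates of $H$ are differences of Lipschitz convex functions $\varphi$. As $t\downarrow0$, the quotients $(\varphi(\gamma(t))-\varphi(x))/t$ decrease to the directional derivative, which is continuous in $\gamma$. Likewise, comparison angles decrease to the angle, which is continuous on pairs of such geodesics. By Dini's theorem, both convergences are uniform. By convexity, the oscillation of $(\varphi\circ\gamma)'$ on $[0,t]$ then tends to zero uniformly. Thus, for a given $\theta>0$ and all sufficiently small $t$:
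\begin{enumerate}
\item if $|H(\gamma(t))-H(x)|\le2\theta t$, then $H\circ\gamma$ is $3\theta$-Lipschitz on $[0,2t]$;
\item $d(\gamma(2t),\gamma'(2t))\le2t\,\angle(\gamma,\gamma')+\theta t/2$ for all $\gamma,\gamma'$.
\end{enumerate}

Write $y=\gamma(t)$. If $y'=\gamma'(t')$ is close enough to $y$, then (1) applies to $\gamma'$ and $t'$, and $d(\gamma(2t),\gamma'(2t))\le\theta t$. Moving $y'$ towards $x$ follows $\gamma'$. Moving $y'$ for a time $s$ towards $\gamma(2t)$ leads, by comparison, to a point within distance $5\theta s$ of $\gamma'(t'+s)$.

These two moves lower and raise $d_x$ at rate $1-5\theta$, and they change $H$ at rate at most $\theta(3+5\Lip H)$. For small $\theta$, their corrections \ref{R2} are as required.
\end{proof}

\section{A Sard theorem}\label{sec:sard}

\subsection{Points as minimizers}
Let $Z\subset X$ be compact. Cover it by the interiors of finitely many balls $B=B_r(p)$ with $B_{2r}(p)$ tiny. For each of them, choose a finite $r/100$-net $(p_j)$ in $B_{2r}(p)$ and functions in $\SC$ equal to $d_{p_j}^2$ on $B$. We call these the \emph{net functions} of $B$. A \emph{frame} over $Z$ is a tuple $h=(h_1,\dots,h_m)$ in $\SC$ containing all net functions. Any finitely many functions in $\DC$ have the form $v\cdot h$, $v\in\R^m$, for a suitable frame.

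Fix a frame and one of the balls $B$.

\begin{lemma}\label{lem:minimizer}
There are a compact convex set $A_0\subset\R^m$ and $0<s\le1$ such that:
\begin{enumerate}
\item $a\cdot h$ is $1$-convex on $B$ whenever $\operatorname{dist}(a,A_0)\le2s$;
\item every $x\in B$ minimizes $a_x\cdot h$ on $B$ for some $a_x\in A_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\ne y$ lie in $B$. Extend the geodesic $yx$ beyond $x$ by the length $r$, and choose $p_j$ within $r/50$ of the endpoint. Then $\angle yxp_j>\pi-1/10$. Convexity and the first variation formula give
\[
 d_{p_j}^2(y)\ge d_{p_j}^2(x)+r\,d(x,y).
\]
Put $\varphi_j=d_{p_j}^2+2s(h_1+\dots+h_m)$ on $B$, and let $A_0$ be the convex hull of the coefficient vectors of the $\varphi_j$. A vector within $2s$ of $A_0$ describes a convex combination of net functions plus a combination of the semiconvex functions $h_i$ with coefficients in $[0,4s]$. Thus (1) holds for small $s$.

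For small $s$ we also have $\max_j(\varphi_j(y)-\varphi_j(x))\ge0$ for all $x,y\in B$. Fix $x$. The open convex set of vectors $z$ such that, for some $y\in B$, $z_j>\varphi_j(y)-\varphi_j(x)$ for all $j$, does not contain $0$. A separating functional has nonnegative coefficients and, after normalization, gives (2).
\end{proof}

Let $A$ be the closed $s$-neighborhood of $A_0$. For $x\in Z\cap B$, put
\[
 C_x=\{a\in A: x\text{ minimizes }a\cdot h\text{ on }Z\cap B\},\qquad
 D_x=C_x-C_x,\qquad N_x=\operatorname{span}D_x.
\]
The set $C_x$ is compact and convex, and contains $a_x$. Therefore,
\begin{equation}\label{eq:constant}
 n\cdot h\text{ constant on }Z,\quad |n|\le s\qquad\Longrightarrow\qquad n\in D_x.
\end{equation}

\subsection{Counting segments}
\begin{lemma}\label{lem:count}
For almost every $v\in\R^m$, only finitely many $x\in Z\cap B$ satisfy $v\in D_x$.
\end{lemma}

\begin{proof}
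Put $\ell(a)=\min_{Z\cap B}a\cdot h$ and consider the convex set $\mathcal K=\{(a,t):a\in A,\ t\le\ell(a)\}$. As in \cite{ELR}, we use the Macbeath regions $M(z)=(\mathcal K-z)\cap(z-\mathcal K)$. They are symmetric and convex, and
\begin{equation}\label{eq:macbeath}
 \bigl(z+\tfrac15M(z)\bigr)\cap\bigl(z'+\tfrac15M(z')\bigr)\ne\varnothing
 \quad\Longrightarrow\quad z'+\tfrac15M(z')\subset z+M(z).
\end{equation}
Indeed, let $z+w/5=z'+w'/5$ with $w\in M(z)$ and $w'\in M(z')$, and let $u\in M(z')$. The reflection of $z'+u/5$ in $z$ equals $\frac13(z-w)+\frac23\bigl(z'+(5w'-3u)/10\bigr)$, which lies in $\mathcal K$.

Call a pair $(x,a)$ \emph{strict} if $a=(a_x+a')/2$ with $a'\in C_x$. Then $a\in C_x$ is an interior point of $A$, and $1$-convexity of $a_x\cdot h$ gives
\begin{equation}\label{eq:strict}
 a\cdot h(y)-\ell(a)\ge d(x,y)^2/4\qquad(y\in Z\cap B).
\end{equation}
Fix $\eps>0$ and assign to a strict pair the point $z=(a,\ell(a)-\eps)$. Since $\mathcal K$ lies below the graph of $b\mapsto b\cdot h(x)$, all $(b,t)\in z+M(z)$ satisfy
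\begin{equation}\label{eq:layer}
 \ell(b)-2\eps\le b\cdot h(x)-2\eps\le t\le\ell(b).
\end{equation}

Choose a maximal family of strict pairs $(x_i,a_i)$ for which the sets $z_i+\frac15M(z_i)$ are disjoint. It is countable, and these sets lie in a layer of volume $2\eps\vol A$. Let $\pr$ be the projection to $\R^m$. As $(0,\pm\eps)\in M(z_i)$, convexity gives $\vol M(z_i)\ge2^{-m}\eps\vol\pr M(z_i)$. Hence $\sum_i\vol\pr M(z_i)$ is bounded independently of $\eps$. The same is then true of the integral of
\[
 n_\eps(v)=\#\{i:v\in20\pr M(z_i)\}.
\]

Let $v\in D_x$. There is a strict pair $(x,a)$ with $a\pm v/4\in C_x$. Since $\ell$ is linear on $C_x$, the associated point $z$ satisfies $v/4\in\pr M(z)$. By maximality and \eqref{eq:macbeath}, we have $z+\frac15M(z)\subset z_i+M(z_i)$ for some $i$. Thus $M(z)\subset5M(z_i)$, so $i$ is counted by $n_\eps(v)$. Moreover, \eqref{eq:layer} for $z_i$ gives $a\cdot h(x_i)-\ell(a)\le\eps$. Therefore $d(x,x_i)^2\le4\eps$ by \eqref{eq:strict}.

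Consequently, the number of points $x$ with $v\in D_x$ is at most $\liminf_j n_{1/j}(v)$. By Fatou's lemma, this is finite almost everywhere.
\end{proof}

We call $v$ \emph{generic} for $Z$ if, for each of the balls $B$ and each integer $j\ge1$, only finitely many $x$ satisfy $v/j\in D_x$. Almost every $v$ is generic. A generic $v$ lies in $N_x$ for only countably many $x$.

\subsection{Construction of moves}
\begin{lemma}\label{lem:moves}
Let $x\in Z$ be an interior point of $B$. Let $\sigma>0$ and $v\in\R^m$ satisfy $\sigma|v|\le s/2$ and $\sigma v\notin D_x$. There are a point $q\in B\setminus\{x\}$ and a vector $e\in\R^m$ with $\nu:=v\cdot e>0$ such that the move $T$ at $x$ along the geodesics to $q$ satisfies
\begin{equation}\label{eq:moves}
 |h(T(y,t))-h(y)-te|\le C\sigma\nu t,\qquad |n\cdot e|\le C\sigma\nu\quad(n\in D_x).
\end{equation}
Here $C=(2m+3)/s$.
\end{lemma}

\begin{proof}
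Let $a_0$ be the midpoint of $a_x$ and the centroid of $C_x$. A nonnegative affine function on $C_x$ is at most $m+1$ times its value at the centroid, hence at most $2(m+1)$ times its value at $a_0$. The point $a_0-\sigma v$ lies in $A\setminus C_x$. Thus there is $q\in Z\cap B$ such that
\[
 e=\frac{h(q)-h(x)}{d(x,q)}\qquad\text{satisfies}\qquad 0\le a_0\cdot e<\sigma\,v\cdot e.
\]
It follows that $\nu>0$ and $0\le a\cdot e\le2(m+1)\sigma\nu$ for all $a\in C_x$. This proves the second estimate.

As $y\to x$, the vectors $a_y$ accumulate only in $C_x$. Let $y$ be close to $x$, put $y_t=T(y,t)$, and let $|w|\le s$. The point $y$ minimizes $a_y\cdot h$, and $(a_y+w)\cdot h$ is convex. Hence
\begin{align*}
 w\cdot(h(y_t)-h(y))&\le(a_y+w)\cdot(h(y_t)-h(y))\\
 &\le t\,(a_y+w)\cdot\frac{h(q)-h(y)}{d(y,q)}
 \le t\bigl(w\cdot e+(2m+3)\sigma\nu\bigr).
\end{align*}
Since this holds for all $|w|\le s$, the first estimate follows.
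\end{proof}

\begin{proposition}[Sard theorem]\label{prop:sard}
Let $Z\subset F^{-1}(0)$ be compact and let $F$ be regular on $Z$. Let $h$ be a frame over $Z$ whose span contains the coordinates of $F$. Let $v,v'$ be generic for $Z$, and put $f=v\cdot h$ and $f'=v'\cdot h$.
\begin{enumerate}
\item The function $f$ has only finitely many critical points in $Z$ relative to $F$.
\item At all but countably many points of $Z$, either $(F,f,f')$ is regular, or there is a sign such that one move tangent to $F$ raises both $f$ and $\pm f'$, and another lowers both.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma=1/j$ be small and $\sigma v\notin D_x$. By \eqref{eq:constant} and \eqref{eq:moves}, the move from Lemma~\ref{lem:moves} raises $f$ at rate $\nu(1-C\sigma|v|)$ and changes $F$ at rate at most $C'\sigma\nu$, where $C'$ does not depend on $x$ or $\sigma$. The map $F$ is uniformly regular on $Z$. Hence, for a large $j$ independent of $x$, the correction \ref{R2} still raises $f$. The same holds for $-v$. Now \ref{R3} proves (1).

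For (2), assume $v,v'\notin N_x$. The preceding argument, with $\sigma$ depending on $x$, applies to any vector outside $N_x$. If $v$ and $v'$ are linearly independent modulo $N_x$, every nontrivial combination of $f$ and $f'$ can therefore be raised by a tangent move. Then $(F,f,f')$ is regular.

Otherwise, $v'=\lambda v+n$ with $\lambda\ne0$ and $n\in N_x$. By \eqref{eq:moves}, the corrected move for $v$ changes $n\cdot h$ at rate $O(\sigma\nu)$. For small $\sigma$, it thus raises both $f$ and $\lambda f'$. The move for $-v$ lowers both.
\end{proof}

\section{Reduction}\label{sec:reduction}

A \emph{regular piece of codimension $k$} is a piece $P=\{F=0,\ f\ge0\}$ such that $F:X\to\R^k$ is regular on $P$ and $(F,f)$ is regular on $P\cap\{f=0\}$. To \emph{cut} a piece by $g\in\DC$ means to replace it by the two pieces obtained by adding the inequality $g\ge0$, respectively $g\le0$. In this section we deduce the main results from the following statement.

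\begin{theorem}\label{thm:cut}
Every regular piece can be divided by finitely many successive cuts into admissible pieces, each of which is empty or contractible.
\end{theorem}

Each cut is applied to one of the pieces present at that stage. Nothing is required of the intermediate pieces.

\subsection{Transversal families}
A countable family $G$ in $\DC$ is \emph{transversal} if it has two properties. First, each $g\in G$ equals a constant $\ge1$ outside a compact set $E_g$, and the sets $E_g$ form a locally finite family. Second, at every point, the members of $G$ vanishing there form a regular map.

A \emph{stratum} of $G$ is a nonempty set defined by prescribing the sign $-$, $0$ or $+$ of every member. By \ref{R1}, the closure of a set defined by sign conditions is obtained by making the inequalities weak. In particular, the strict conditions can be satisfied if and only if the weak ones can.

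\begin{lemma}\label{lem:general-position}
Let $G$ be transversal and let $u\in\DC$ equal $1$ outside a compact set $E$. An arbitrarily small perturbation of $u$ inside $E$ makes $G\cup\{u\}$ transversal.
\end{lemma}

\begin{proof}
Choose a cut-off function $\chi$, supported in $E$ and equal to $1$ near $\{u=0\}$. Only finitely many subfamilies $F$ of $G$, including the empty one, have a common zero in $E$. Choose a frame $h$ over $E$ that spans these subfamilies and $u$. Let $v\cdot h$ be close to $u$, with $v$ generic for all the sets $F^{-1}(0)\cap E$. Let $t$ be a small number different from the finitely many critical values given by Proposition~\ref{prop:sard}. Replace $u$ by $u+\chi\cdot(v\cdot h-t-u)$.
\end{proof}

\subsection{The dual polyhedron}
\begin{proposition}\label{prop:reduction}
Theorem~\ref{thm:cut} implies Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
\emph{Step 1: Cells.} Repeated application of Lemma~\ref{lem:general-position} gives a transversal family $G_0$ such that the sets $\{g<0\}$ cover $X$ and the sets $E_g$ refine $\mathcal U$. We construct transversal families $G_0\subset G_1\subset\cdots$ and closed sets $X=R_0\supset R_1\supset\cdots$. Each $R_k$ will be a union of strata of $G_k$ on which at least $k$ members vanish.

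Let $Y\subset R_k$ be a stratum on which exactly $k$ members vanish, and let $F$ be the map formed by them. Then $Y$ is open in $R_k$. Multiply the other members of $G_k$ by their signs on $Y$, take the infimum, and truncate it to $[-1,1]$. Call the result $f$. Some $g_0\in G_0$ is negative on $Y$, so $f=-1$ outside $E_{g_0}$, and only finitely many members affect $f$. Thus $f\in\DC$. By \ref{R1}, $\overline Y=\{F=0,\ f\ge0\}$ is a regular piece.

Cut this piece according to Theorem~\ref{thm:cut}. Changing the cutting functions away from $\overline Y$, we may assume that they equal $1$ outside $E_{g_0}$. Do this for all $Y$, and add the cutting functions one at a time to $G_k$, perturbing them by Lemma~\ref{lem:general-position}. This defines $G_{k+1}$. By Lemma~\ref{lem:pieces}, small perturbations do not change the homotopy types of the resulting pieces.

For each nonempty resulting piece, the set $c$ obtained by making its inequalities strict is called a \emph{cell of level $k$}. Its closure $\overline c$ is the contractible piece itself. The cells of level $k$ are disjoint and open in $R_k$. Let $R_{k+1}$ be the complement of their union in $R_k$. It has the required form.

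By \ref{R1}, each compact set misses $R_k$ for large $k$. Hence $G=\bigcup G_k$ is transversal, and the cells form a locally finite partition of $X$. For a cell $c$ of level $k$ we have
\begin{equation}\label{eq:frontier}
 c\subset R_k\setminus R_{k+1},\qquad \overline c\setminus c\subset R_{k+1}.
\end{equation}

\smallskip
\emph{Step 2: Normalization.} Put $J(x)=\{g\in G:|g(x)|<1\}$. After multiplying the members of $G$ by large constants, we may assume the following for every $x$:
\begin{itemize}
\item[$(*)$] The family $J(x)$ is regular at $x$. If the signs at $x$ of any members of $J(x)$ are replaced by zero, the resulting sign pattern of $G$ occurs at some point of $X$.
\end{itemize}
Indeed, each point $p$ has a neighborhood on which the members vanishing at $p$ form a regular map and all other members keep their signs. Take a locally finite cover by compact sets $L_\alpha$ contained in such neighborhoods of points $p_\alpha$. Scale each $g$ so that $|g|\ge1$ on every $L_\alpha$ with $g(p_\alpha)\ne0$. Then, for $x\in L_\alpha$, all members of $J(x)$ vanish at $p_\alpha$. Now $(*)$ follows from \ref{R1} at $p_\alpha$.

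Write each cell as $c=\{F_c=0,\ f_c>0\}$. Here $F_c$ consists of its equations, and $f_c$ is the infimum of the signed members of $G$ in its inequalities, truncated to $[-1,1]$. Put
\[
 e_c=\max(|F_c|_\infty,\,-f_c)\ge0.
\]
For $0<\tau<1$, let $x^\tau$ be a point whose signs arise from those of $x$ by making all $g$ with $|g(x)|<\tau$ vanish. Then
\begin{equation}\label{eq:rounding}
 e_c(x)<\tau\iff x^\tau\in\overline c,\qquad
 |F_c(x)|_\infty<\tau\le f_c(x)\iff x^\tau\in c.
\end{equation}

\smallskip
\emph{Step 3: The map.} Put $\eps_k=1-2^{-k-1}$. For a cell $c$ of level $k$, set $\eps_c=\eps_k$ and $\rho_c=\max(\eps_c-e_c,0)$. Define
\[
 \Phi=(\rho_c,\ \rho_cF_c)_c,\qquad K=\Phi(X).
\]
The sets $\{\rho_c>0\}$ form a locally finite cover of $X$ by relatively compact sets. Hence $\Phi:X\to K$ is proper.

The \emph{zone} of $c$ is the set where $\rho_c>0$ and $\rho_b=0$ for all cells $b$ of higher level. The zones cover $X$. Let $x$ lie in the zone of a cell $c$ of level $k$, and put $\tau=\eps_{k+1}$. By \eqref{eq:rounding}, $x^\tau$ lies in $\overline c$ and in no cell of higher level. By \eqref{eq:frontier}, $x^\tau\in c$. Thus $f_c(x)\ge\eps_{k+1}$.

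For any other cell $c'$ of level $k$, some function occurring in the inequalities of $c$ is zero or has the opposite sign on $c'$. Hence $\rho_{c'}(x)=0$.

A cell $c'$ of lower level is defined by members of $G_k$. Each of them is either a coordinate of $F_c$, or has on the zone a fixed sign and absolute value at least $\eps_{k+1}$. If a member of the second kind violates the condition imposed on it by $c'$, then $\rho_{c'}=0$ on the zone. Otherwise, these members do not affect $e_{c'}$, and $F_{c'}$ consists of coordinates of $F_c$.

Consequently, on the zone of $c$ we have
\begin{equation}\label{eq:zone}
 \Phi=\Phi_c\circ F_c,
\end{equation}
where $\Phi_c$ is an injective semialgebraic map on the cube $(-\eps_k,\eps_k)^k$ with finitely many nonzero coordinates. It depends only on the sign conditions defining the cells. The value $\Phi(x)$ determines the zone containing $x$. Thus the fibers of $\Phi$ are the nonempty sets among
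\begin{equation}\label{eq:fiber}
 \{F_c=w,\quad f_c\ge\eps_{k+1},\quad e_b\ge\eps_b\text{ for all $b$ of level}>k\},
 \qquad |w|_\infty<\eps_k.
\end{equation}
Only finitely many cells $b$ matter here.

\smallskip
\emph{Step 4: The fibers.} In \eqref{eq:fiber}, move $w$ linearly to $0$, and move all thresholds $\eps_b$ linearly to $\eps_{k+1}$. All pieces in this family are admissible. To see this, let $x$ belong to one of them. By $(*)$ and \ref{R1}, there is a move at $x$ that increases $|g|$ for every $g\in J(x)$ with $|g(x)|\ge\eps_{k+1}$, while it keeps $F_c$ fixed or changes it in any prescribed direction. Such a move raises all those functions $f_c$ and $e_b$ whose inequalities are active at $x$.

At the end of the deformation, the inequalities for the $e_b$ are redundant. Indeed, if $F_c(x)=0$ and $f_c(x)\ge\tau=\eps_{k+1}$, then $x^\tau\in c$. Hence $x^\tau\notin\overline b$, and $e_b(x)\ge\tau$. We are left with $\{F_c=0,\ f_c\ge\tau\}$. Now decrease $\tau$ to $0$. By $(*)$ and \ref{R1}, this is again a family of admissible pieces, and it ends with $\overline c$.

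By Lemma~\ref{lem:pieces}, every set \eqref{eq:fiber} is a nonempty contractible neighborhood retract of $X$. It is therefore an absolute retract.

\smallskip
\emph{Step 5: The image.} We have shown that
\begin{equation}\label{eq:image}
 K=\bigcup_{k}\ \bigcup_{c\text{ of level }k}\Phi_c\bigl((-\eps_k,\eps_k)^k\bigr).
\end{equation}
If $X$ is compact, $K$ is a compact semialgebraic set, hence a finite polyhedron \cite[Theorem~9.2.1]{BCR}. In general, the open subsets $\{\rho_c>0\}$ of $K$ are semialgebraic, and each meets only finitely many others. Thus $K$ is a locally compact, paracompact, locally semialgebraic space. Such spaces are triangulable \cite[Chapter~II, \S4]{DK}.

By \ref{R1}, all levels are at most $\dim X$, so $\dim K\le\dim X$. For the converse, choose in advance a locally finite family of closed Euclidean balls in $X$ whose dimensions have supremum $\dim X$. A map with sufficiently small fibers cannot send such a ball to a polyhedron of lower dimension. Hence equality holds once $\mathcal U$ has been suitably refined.
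\end{proof}

\subsection{Stability}
\begin{proposition}\label{prop:stability}
Theorem~\ref{thm:cut} implies Theorem~\ref{thm:stability}.
\end{proposition}

\begin{proof}
The limit $X$ is GCBA \cite[Example~4.3]{LN}. There is $r_1>0$ such that all balls of radius $2r_1$ in $X$ and in the $X_i$ are tiny. In Subsection~\ref{subsec:dc} and in the choice of frames we use only radii $r\le r_1$. We regard all spaces as subsets of one metric space in which $X_i\to X$.

A function $u\in\DC$ is given by a formula involving finitely many points of $X$. Replacing these by nearby points of $X_i$ gives functions $u^i$ converging uniformly to $u$. Their Lipschitz constants are uniformly bounded. For $u\in\SC$, so are their semiconvexity constants.

Carry out Step~1 above for $X$ and a cover by sets of diameter less than $\eps/2$. We obtain a finite family $G=\{g_1,\dots,g_N\}$. Choose a frame $h$ over $X$ spanning $G$, and replace the $g_j$ successively by nearby functions $v_j\cdot h-t_j$, as follows. The vector $v_j$ is generic for the zero set $Z$ of every subfamily of $\{g_1,\dots,g_{j-1}\}$. The number $t_j$ avoids the values of $v_j\cdot h$ at the countably many points $x$ of these sets with $v_j\in N_x(Z)$. Here the notation records the dependence on $Z$. By Lemma~\ref{lem:pieces}, the same sign patterns occur as before, and the closed cells remain contractible.

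Let $x\in X$, and let $F$ consist of the members vanishing at $x$. Their vectors $v_j$ are linearly independent modulo $N_x(X)$. Indeed, let $Z$ be the zero set of the members of $F$ preceding $g_j$. Then $N_x(Z)$ contains $N_x(X)$ and, by \eqref{eq:constant}, the vectors of these preceding members. It does not contain $v_j$.

Let $v$ be a nontrivial combination of these vectors. Apply Lemma~\ref{lem:moves} with $Z=X$ and $C\sigma|v|\le1/2$ to obtain $q$ and $e$, and choose $q_i\in X_i$ converging to $q$. For large $i$, the proof of Lemma~\ref{lem:minimizer} applies to $h^i$ on the corresponding ball of $X_i$, with the same $A_0$ and $s$. If points $y_i\in X_i$ converge to $x$, the vectors $a_{y_i}$ accumulate only in $C_x$. Hence the proof of the first estimate in \eqref{eq:moves} applies to the geodesics from $y_i$ to $q_i$. These moves raise $v\cdot h^i$ at rate $\nu/2$.

Finitely many $v$ suffice. Thus there are $\mu>0$ and a neighborhood of $x$ in which $F^i$ is $\mu$-regular for all large $i$. By compactness, the family $G^i$ is transversal for large $i$.

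Let $P$ be a piece defined by weak sign conditions on members of $G$, and let $P^i\subset X_i$ be the corresponding piece. If $P$ is empty, so is $P^i$ for large $i$. Otherwise, as in Lemma~\ref{lem:pieces}, uniform regularity gives retractions $\pi^i$ onto $P^i$, defined on the part of $X_i$ in a fixed neighborhood of $P$. Their displacement is bounded by a fixed multiple of the violation of the conditions.

Partitions of unity and barycenters provide continuous maps $\alpha_i:X\to X_i$ and $\beta_i:X_i\to X$ whose displacements tend to zero; compare \cite{Petersen}. As in Lemma~\ref{lem:pieces}, geodesic homotopies show that $\pi^i\circ\alpha_i|_P$ and $\pi\circ\beta_i|_{P^i}$ are homotopy inverse for large $i$.

Therefore the same sign patterns occur for $G^i$ as for $G$. The sign conditions of the cells define a partition of $X_i$ that satisfies \eqref{eq:frontier} and has contractible closed cells. Steps~2--5 apply to it and give a surjection whose fibers are absolute retracts. By \eqref{eq:zone} and \eqref{eq:image}, its image is the same set $K$ as for $X$. Each fiber lies in a set $\{g^i<0\}$ with $g\in G_0$, and hence has diameter less than $\eps$ for large $i$.
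\end{proof}

\section{Induction}\label{sec:induction}

It remains to prove Theorem~\ref{thm:cut}. Both arguments in this section use downward induction on the number $k$ of equations. They take place in a fixed compact set. By \ref{R1}, the sets under consideration are empty when $k$ exceeds the dimension of a neighborhood of this compact set.

\subsection{Uniformly regular functions}
\begin{proposition}\label{prop:morse}
Let $U\subset X$ be open and relatively compact. Let $F:X\to\R^k$ be regular on $Z=F^{-1}(0)\cap\overline U$, and let $f\in\DC$ have no critical points in $Z\cap\partial U$ relative to $F$. For every $\eps>0$ there is $\tilde f\in\DC$ such that $\tilde f-f$ is supported in $U$, $|\tilde f-f|\le\eps$, and $(F,\tilde f)$ is uniformly regular on the complement of a finite set in $Z$.
\end{proposition}

We make $f$ steep around each critical point. This creates new critical points only on a level set of higher codimension, to which the inductive hypothesis applies.

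\begin{proof}
Tangent moves are tangent to $F$, unless stated otherwise.

\smallskip
\emph{Step 1: Generic functions.} Choose a cut-off function $\chi$, supported in $U$ and equal to $1$ on an open neighborhood $U_0$ of the critical set of $f$ in $Z$. Replace $f$ by $f+\chi\cdot(v\cdot h-f)$, where $v$ is generic and $v\cdot h$ is close to $f$. By Proposition~\ref{prop:sard}, the critical set becomes a finite set $\Sigma\subset U_0$. We may assume $\Sigma\ne\varnothing$.

Let $\delta\in\DC$ be the truncated distance from $\Sigma$, and put $M=4(\Lip f+3)$. Choose $r>0$ with $3Mr<\eps/2$ and $\{\delta\le3r\}\subset U_0$. By Lemma~\ref{lem:radial}, we may also assume that tangent moves raise and lower $\delta$ at rate $1/4$ on $Z\cap\{0<\delta\le3r\}$.

Enlarge the frame so that it spans $f$ and $\delta$. Perturb $f$ once more as above, and choose a small perturbation $\omega=v'\cdot h-t$ of $M(\delta-2r)$ with $v'$ generic. We can arrange the following.
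\begin{enumerate}[label=(\alph*)]
\item\label{a} The function $f$ has no critical points in $Z\cap\{\delta\ge r\}$.
\item\label{b} We have $\omega<0$ on $\{\delta\le r\}$ and $\omega>0$ on $\{\delta\ge3r\}$.
\item\label{c} At each point of $Z\cap\{0<\delta\le3r\}$, one tangent move raises both $\omega$ and $f+\omega$ at rate $1$, and another lowers both at rate $1$.
\item\label{d} The set $W=Z\cap\{\omega=0\}$ misses the countable exceptional set of Proposition~\ref{prop:sard}(2).
\end{enumerate}
Property \ref{d} is achieved by the choice of $t$. By \ref{c}, the map $(F,\omega)$ is regular on $W$. Put
\[
 f_*=f+\min(0,\omega).
\]
By \ref{a}--\ref{c} and \ref{R3}, the map $(F,f_*)$ is uniformly regular on $Z\setminus(W\cup\Sigma)$.

\smallskip
\emph{Step 2: Critical points on $W$.} Let $W_0\subset W$ be the compact set where $(F,\omega,f)$ is not regular. At the points of $W\setminus W_0$, moves tangent to $(F,\omega)$ show that $(F,f_*)$ is regular.

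Let $W^\pm$ be the set of points of $W_0$ at which one tangent move raises both $f$ and $\pm\omega$, and another lowers both. These two sets are open in $W_0$ and cover it by \ref{d}. They are disjoint, since four such moves would make $(F,\omega,f)$ regular. Hence both are compact. Since $f_*=\min(f,f+\omega)$, the map $(F,f_*)$ is regular on $W^+$. It remains to modify $f_*$ near $W^-$.

Choose open sets $U',U''$ with
\[
 W^-\subset U',\qquad \overline{U'}\subset U'',\qquad
 \overline{U''}\subset\{r<\delta<3r\}\setminus W^+.
\]
We take $U''$ so small that the moves defining $W^-$ exist, with a uniform rate, at all its points. Let $\chi'$ be a cut-off function supported in $U''$ and equal to $1$ near $\overline{U'}$.

Let $\eta>0$ be small. Apply the inductive hypothesis to $(F,\omega)$, $f$ and $U'$. It gives $u\in\DC$, supported in $U'$, such that $|u|\le\eta$ and $(F,\omega,f+u)$ is uniformly regular on $W\cap\overline{U'}$ outside a finite set. For a large number $\beta$, chosen after $u$, define
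\begin{equation}\label{eq:ridge}
 \tilde f=f_*+\max\bigl(0,\ u+2\eta\chi'-\beta|\omega|\bigr).
\end{equation}
The second summand is supported in $U''$ and is at most $3\eta$. Thus the conditions on the support and the size of the total change are satisfied.

\smallskip
\emph{Step 3: Uniform regularity.} By \ref{R3}, it suffices to raise and lower $\tilde f$ by tangent moves at a uniform rate outside a finite set. There are four cases.

Near a point of $W\cap\overline{U'}$, the function $\tilde f$ is the sum of $f+u$ and a function of $\omega$. We use the moves tangent to $(F,\omega)$ given by the choice of $u$.

Near a point of $W\cap(\overline{U''}\setminus\overline{U'})$, we have $u=0$. The compact set $W\cap(\overline{U''}\setminus U')$ misses $W_0$. On it, moves tangent to $(F,\omega)$ raise and lower $f$ at a rate independent of $\eta$. They change the second summand of \eqref{eq:ridge} at rate at most $2\eta\Lip\chi'$. For small $\eta$, they raise and lower $\tilde f$.

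Near a point of $Z\setminus U''$, we have $\tilde f=f_*$. The map $(F,f_*)$ is regular on the compact set $W\setminus U''$ by Step~2, and uniformly regular on $Z\setminus(W\cup\Sigma)$ by Step~1.

Finally, consider a point of $(Z\cap U'')\setminus W$. Here one tangent move raises $f_*$ and lowers $|\omega|$, and another does the opposite. Where $\omega>0$, this is the choice of $U''$. Where $\omega<0$, it is \ref{c}. The rates are at least some $\mu>0$ independent of the point and of $\beta$. Take $\beta\ge\Lip(u+2\eta\chi')/\mu$. Then the first move does not decrease the second summand of \eqref{eq:ridge}, and the second move does not increase it. Thus they raise and lower $\tilde f$ at rate $\mu$.
\end{proof}

\subsection{Contractible pieces}
\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $P=\{F=0,\ f\ge0\}$ be a nonempty regular piece of codimension $k$. Choose $\eps>0$ such that $(F,f)$ is regular on $P\cap\{f\le2\eps\}$. Apply Proposition~\ref{prop:morse} to the intersection of $\{f>2\eps\}$ with a relatively compact open neighborhood of $P$. This changes neither the sign of $f$ nor its values near $\{f=0\}$. We may therefore assume that $(F,f)$ is uniformly regular on $P\setminus\Sigma$, where $\Sigma\subset P\cap\{f>0\}$ is finite.

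Apply Lemma~\ref{lem:radial} to $H=(F,f)$ at the points of $\Sigma$, and choose $r$ and $\theta$ that work for all of them. We may assume that the balls $B_{2r}(x)$, $x\in\Sigma$, are tiny, disjoint, and contained in $\{f>0\}$. Put $\delta_x=\min(d_x,2r)$.

Let $x\in\Sigma$, and let $t_-<f(x)<t_+$ with $t_+-t_-\le\theta r$. We claim that
\begin{equation}\label{eq:tube}
 N=\{F=0,\quad t_-\le f\le t_+,\quad \delta_x\le r\}
\end{equation}
is admissible and contractible. At $x$, no inequality is active. At all other points of $N$, the map $(F,f)$ is regular. Where $\delta_x=r$, Lemma~\ref{lem:radial} and \ref{R3} show that $(F,f,\delta_x)$ is regular. Thus $N$ is admissible.

The same holds for the pieces $N_\lambda$ obtained by multiplying $r$ and $t_\pm-f(x)$ by $\lambda\in(0,1]$. By Lemma~\ref{lem:pieces}, all inclusions $N_\lambda\subset N$ are homotopy equivalences. For small $\lambda$, the inclusion is also null-homotopic: contract along geodesics to $x$ and apply a neighborhood retraction onto $N$. This proves the claim.

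For $t\ge0$, consider
\[
 L_t=\{F=0,\quad f=t,\quad \delta_x\ge r\text{ for all }x\in\Sigma\cap f^{-1}(t)\}.
\]
Combine its inequalities into one by taking the minimum, or use the inequality $1\ge0$ if there are none. By Lemma~\ref{lem:radial}, $L_t$ is then a regular piece of codimension $k+1$. By induction, it can be cut into admissible pieces that are empty or contractible. By Lemma~\ref{lem:pieces}, there is $0<\eta_t\le\theta r/2$ such that these pieces keep both properties when $f=t$ is replaced by $t_-\le f\le t_+$, for any interval $[t_-,t_+]\subset[t-\eta_t,t+\eta_t]$.

Choose disjoint intervals of this kind in $(0,\infty)$ that contain the values $t\in f(\Sigma)$ in their interiors. By compactness, we can complete them to a finite subdivision of $[0,\max_Pf+1]$ in which every further interval lies in $[t-\eta_t,t+\eta_t]$ for some $t\notin f(\Sigma)$.

Cut $P$ by the levels of $f$ at the interior points of this subdivision. From the slab associated with $t$, cut off the pieces \eqref{eq:tube} for $x\in\Sigma\cap f^{-1}(t)$. Apply to the rest of the slab the cuts found for $L_t$. Up to inequalities that are nowhere active, the resulting pieces are those considered above. Each of them is admissible, and is empty or contractible.
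\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:stability}]
Combine Theorem~\ref{thm:cut} with Propositions~\ref{prop:reduction} and~\ref{prop:stability}.
\end{proof}

\end{document}
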